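\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\O}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\RK}{\mathbb H}

\newtheorem{thm}{Theorem}
\newtheorem{condition}[thm]{Condition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{assumption*}{Assumption}

\title[Multidimensional diffusions at every sampling frequency]{Nonparametric Bayesian estimation in a multidimensional diffusion model at every sampling frequency}
\author{Claude}
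\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A reflected diffusion in a bounded convex domain of $\R^d$ is observed at $N$ times spaced $D$ apart. We show that the minimax $L^2$-rate for its diffusivity over H\"older balls of any smoothness $s>1$ is
$$N^{-\frac{s}{2s+d}}+(D/N)^{\frac{s}{2s+d+2}}+(ND)^{-\frac{s}{d-2}},$$
the last term being present only if $d\ge3$. This holds uniformly in $N^{-\bar a}\le D\le 1$ for any $\bar a<1$, and so includes low frequency data. The rate is attained by the posterior from a wavelet prior that depends on neither $N$ nor $D$, and adaptively in $s$ by a mixture of such priors. Rescaled Gaussian priors attain it for all $s>1+d/2$, up to a logarithmic factor in the last term. This extends a theorem of Hoffmann and Ray to the whole range of sampling frequencies.

\medskip
\noindent\textit{MSC2020 subject classifications}: 62G20, 62F15, 60J60.

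\noindent\textit{Keywords}: posterior contraction, reflected diffusions, minimax rates, stability estimates, Gaussian processes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\O\subset\R^d$ be a bounded convex domain with smooth boundary, filled with a medium of diffusivity $f>0$. The concentration of a substance that spreads through $\O$ and cannot leave it solves $\partial_tu=\LL_fu:=\nabla\cdot(f\nabla u)$ with Neumann boundary conditions. A single particle of the substance moves according to
\begin{equation}\label{eq:sde}
dX_t=\nabla f(X_t)\,dt+\sqrt{2f(X_t)}\,dB_t+\mathbf n(X_t)\,d\ell_t,
\end{equation}
where $B$ is a Brownian motion, $\mathbf n$ is the inward normal and $\ell$ is the boundary local time. We start $X$ from its invariant law, which is uniform whatever $f$ is, and wish to recover $f$ from
$$X^N=(X_0,X_D,\dots,X_{ND}).$$

Hoffmann and Ray \cite{HR} considered $D=N^{-a}$. They proved that posteriors from rescaled Gaussian priors contract about an $s$-smooth truth at the optimal rate $N^{-s/(2s+d)}$, provided that
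\begin{equation}\label{eq:HR}
\frac12<a<1,\qquad s>\max\Big(4+\frac d2,\ \frac{2-ad}{2a-1},\ \frac{d(1+a)}{2(1-a)}\Big).
\end{equation}
In particular, $a$ has to lie between $1/2$ and $(2s-d)/(2s+d)$. We treat every $a\in[0,1)$, that is, everything from a fixed sampling interval up to the point where the horizon $T=ND$ stops growing. For all $d\geq 1$ and $s>1$, the minimax rate turns out to be
\begin{equation}\label{eq:phases}
\begin{cases}
N^{-\frac{s(1+a)}{2s+d+2}}&\text{if }\ 0\le a\le\frac{2}{2s+d},\\[2pt]
N^{-\frac{s}{2s+d}}&\text{if }\ \frac{2}{2s+d}\le a\le\frac{2s+2}{2s+d},\\[2pt]
N^{-\frac{s(1-a)}{d-2}}&\text{if }\ \frac{2s+2}{2s+d}\le a<1.
\end{cases}
\end{equation}
The third range is empty for $d\le2$. Bounded wavelet priors attain \eqref{eq:phases} exactly. The Gaussian priors of \cite{HR}, suitably rescaled, attain it under the single smoothness condition $s>1+d/2$. The one exception is that in the third range our $L^2$-bound for them, though not our $L^1$-bound, has an extra logarithmic factor.

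The proofs in \cite{HR} expand the transition density in small time and build tests from a least squares estimator. We work with the exact transition density and need three ingredients:
\begin{itemize}
\item[(i)] a pointwise upper bound, uniform in $D$, on the effect that a change of $f$ has on the transition density;
\item[(ii)] a lower bound of the same order for the Hellinger distance, again uniform in $D$;
\item[(iii)] a description of the holes that the observed path leaves in $\O$.
\end{itemize}
Together, (i) and (ii) say that the experiment is well-posed at spatial scales above $\sqrt D$ and loses exactly one derivative below $\sqrt D$. Ingredient (iii) produces the third rate. These are combined through the martingale method of Walker \cite{Walker}, used for Markov chains in \cite{Xing,MH}, so that no preliminary estimator is needed.

We turn to related work. For $d=1$, optimal rates are known for high frequency data \cite{H99,CGR} and for fixed $D$ \cite{GHR}, and Bayesian procedures are studied in \cite{NS,Abraham}. Chorowski \cite{Chorowski} gave one scalar estimator that is optimal in both settings when $s=1$, and raised the question of joint asymptotics in $D$ and $T$.

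For $d\ge2$ and fixed $D$, Nickl \cite{Nickl} proved posterior consistency in model \eqref{eq:sde}, with a logarithmic rate in general. He also bounded the Kullback--Leibler divergence by $\|f-f_0\|_{H^{-1}}^2$. The best rate for $f$ that we know of is due to Alberti, Barnes, Jambhale and Nickl \cite{ABJN}, who obtain $N^{-(s-1)/(2s+d+2)}$ in $L^1$ for $s>\max(2+d/2,2d-1)$. The case $a=0$ of our results replaces this by $N^{-s/(2s+d+2)}$ in $L^2$ and shows that it is optimal. Our proof of (ii) starts from the spectral identity used in \cite{Nickl,ABJN}, and shares with \cite{ABJN} the idea of using many eigenfunctions to imitate a simple test function. The derivative formula behind (i) was studied at fixed $D$ by Giordano and Wang \cite{GW}.

Ribordy \cite{Ribordy} recently studied a different model, with many independent paths and a sparse class of diffusion matrices. He finds the minimax rate within a window of time steps, and leaves it open on both sides of the window. He also shows that for $d\ge3$ the number of paths alone limits the accuracy, which is the counterpart of our lower bound in the third range.

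\section{Main results}

\subsection{Setup and notation}\label{sec:setup}

We assume $\mathrm{vol}(\O)=1$. Fix $f_{\min}\in(0,1/2)$, a compact set $\mathcal K\subset\O$ with non-empty interior, and open sets $\mathcal K\subset\O_0\Subset\O_1\Subset\O_2\Subset\O$. As in \cite{HR,Nickl,ABJN}, the diffusivity is known near the boundary:
\begin{align*}
\F_0&=\{f\in\C(\overline\O):f\ge2f_{\min},\ f=1\text{ on }\O\setminus\mathcal K\},\\
\F_s(M)&=\{f\in\F_0:\|f-1\|_{\C^s}\le M\}.
\end{align*}
We write $f=\Phi(w)$ and $f_0=\Phi(w_0)$, with the link function $\Phi(x)=f_{\min}+(1-f_{\min})e^x$ of \cite{HR}. The functions $w$ and $f-f_0$ are extended by zero to $\R^d$. For a fixed $\alpha\in(0,1)$, let
$$\W(R)=\{w:\ \mathrm{supp}(w)\subseteq\overline{\O_0},\ \|w\|_{\C^{1+\alpha}(\R^d)}\le R\}.$$

By $X$ we mean the stationary diffusion with Dirichlet form $\int_\O f|\nabla u|^2$, $u\in H^1(\O)$. It is the strong solution of \eqref{eq:sde} when $\nabla f$ is Lipschitz \cite{Tanaka}. Its law is $\PP_f$, its semigroup is $P_{t,f}=e^{t\LL_f}$, and its symmetric transition density is $p_{t,f}(x,y)$. We also index these objects by $w$. A prior $\Pi$ gives the posterior
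$$d\Pi(f|X^N)\propto\prod_{i=1}^Np_{D,f}(X_{(i-1)D},X_{iD})\,d\Pi(f).$$

\begin{assumption*}[Sampling regime]
There is a fixed $\bar a\in(0,1)$ such that $N^{-\bar a}\le D=D_N\le1$.
\end{assumption*}

This is in force for all statistical results. Replacing the upper bound $1$ by another number only changes constants. Given $s>1$, put
\begin{equation}\label{eq:delta}
\delta=\delta(s)=\max\big(N^{-\frac1{2s+d}},(D/N)^{\frac1{2s+d+2}}\big).
\end{equation}
Let $\rho=T^{-1/(d-2)}$ and $\tilde\rho=(\log N/T)^{1/(d-2)}$ if $d\ge3$, and $\rho=\tilde\rho=0$ if $d\le2$. Our rates are
\begin{equation}\label{eq:rate}
\eta_N=\delta^s+\rho^s,\qquad\tilde\eta_N=\delta^s+\tilde\rho^s .
\end{equation}
For $D=N^{-a}$, the order of $\eta_N$ is \eqref{eq:phases}, and $\tilde\eta_N\simeq\eta_N$ whenever $a<(2s+2)/(2s+d)$.

\textbf{Wavelets and constants.} Let $\{\psi_{lk}:l\ge J_0\}$ be a Daubechies basis of $L^2(\R^d)$, with the scaling functions included in level $J_0$; see \cite[Chapter 4]{GN}. Its regularity and its number of vanishing moments exceed $s+1$ for every $s$ under consideration. The support $E_{lk}$ of $\psi_{lk}$ is a cube of side $\simeq2^{-l}$. Let $I_l$ and $I_l'$ be the sets of $k$ for which $E_{lk}$ meets $\overline{\O_0}$ and $\mathcal K$, respectively, so that $\#I_l\lesssim2^{ld}$. We take $J_0$ so large that $E_{lk}\subset\O_1$ for $k\in I_l$ and $E_{lk}\subset\O_0$ for $k\in I'_l$. Write
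$$v_{lk}=\langle v,\psi_{lk}\rangle,\qquad b_l(v)=2^{ld/2}\max_k|v_{lk}|,\qquad\|v\|_{B^{-1}_{\infty1}}=\sum_l2^{-l}b_l(v).$$
The H\"older seminorm is $[\cdot]_\alpha$. The constants $c,C$, and those implied by $\lesssim$ and $\simeq$, never depend on $N$ or $D$. We write $G_t(x)=t^{-d/2}e^{-c|x|^2/t}$, where $c>0$ may change from line to line.

\subsection{Gaussian process priors}

\begin{condition}\label{cond}
For some $s>1+d/2$, $V=V_N$ is a centred Gaussian Borel random element of $\C(\overline\O)$ whose reproducing kernel Hilbert space $\RK$ satisfies $\|v\|_{H^s(\O)}\le C\|v\|_\RK$, with $C$ independent of $N$.
\end{condition}

Let $\chi$ be smooth, equal to $1$ on $\mathcal K$ and to $0$ outside $\O_0$. The prior is the law of
\begin{equation}\label{eq:prior}
f=\Phi\big(\delta^{d/2}\chi V\big).
\end{equation}
If $D\le N^{-2/(2s+d)}$, then $\delta^{d/2}=N^{-d/(4s+2d)}$ and \eqref{eq:prior} is exactly the prior of \cite{HR}.

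\begin{thm}\label{thm:GP}
Let $\Pi$ be the prior \eqref{eq:prior}, with $V$ satisfying Condition \ref{cond}. Let $f_0\in\F_0$, and suppose that there are $v_N\in\RK$ with
\begin{itemize}
\item[(i)] $\|v_N\|_\RK\lesssim1$ and $\|w_0-\chi v_N\|_\infty\lesssim\delta^s$;
\item[(ii)] $\|w_0-\chi v_N\|_{B^{-1}_{\infty1}}\lesssim\delta^{s+1}$ for those $N$ for which $D>\delta^2$.
\end{itemize}
Then for $M$ large enough and for every $M_N\to\infty$,
$$\E_{f_0}\Pi\big(\|f-f_0\|_2>M\tilde\eta_N\,\big|\,X^N\big)\to0,\qquad
\E_{f_0}\Pi\big(\|f-f_0\|_1>M_N\eta_N\,\big|\,X^N\big)\to0 .$$
\end{thm}

Under \eqref{eq:HR}, hypothesis (ii) is void and $\tilde\eta_N\simeq N^{-s/(2s+d)}$, while (i) is among the hypotheses of \cite[Theorem 2]{HR}. That theorem is therefore a special case. The two examples of \cite{HR} carry over.

\begin{cor}\label{cor:examples}
Let $s>1+d/2$. The conclusions of Theorem \ref{thm:GP} hold in each of the following cases.
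\begin{itemize}
\item[(a)] $V$ is the Mat\'ern process with spectral density $(1+|\xi|^2)^{-s}$, and $f_0\in\F_0\cap H^s$.
\item[(b)] $V=\sum_{l\le J}\sum_{k\in I_l}2^{-ls}g_{lk}\psi_{lk}$, with $2^{-J}\simeq\delta$ and $g_{lk}$ i.i.d.\ standard normal, and $f_0\in\F_0\cap H^s\cap\C^s$.
\end{itemize}
\end{cor}

\subsection{The minimax rate}

No procedure can improve on $\eta_N$, even for the weaker $L^1$-loss.

\begin{thm}[Minimax lower bound]\label{thm:lower}
For $s>1$ and $M>0$ there is $c>0$ such that, for all large $N$,
$$\inf_{\widehat f}\ \sup_{f\in\F_s(M),\ \|f-1\|_{H^s}\le M}\E_f\|\widehat f-f\|_1\ge c\,\eta_N,$$
where $\widehat f$ ranges over all estimators based on $X^N$.
\end{thm}

To match this for all $s>1$ without a logarithm, we use bounded series priors as in \cite{GN11,NS}. For $A>0$ and $\sigma>1$, let $\Pi_\sigma$ be the law of
\begin{equation}\label{eq:unif}
f=\Phi\Big(A\sum_{l\ge J_0}\sum_{k\in I_l'}2^{-l(\sigma+d/2)}U_{lk}\psi_{lk}\Big),\qquad U_{lk}\ \text{i.i.d.\ uniform on }[-1,1].
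\end{equation}
This prior involves neither $N$ nor $D$. If we only know that $s\in[s_-,s_+]\subset(1,\infty)$, we mix over the grid $\mathcal S_N=\{s_-+j/\log N:j=0,1,\dots\}\cap[s_-,s_+]$, with weights of the type used in \cite{LV}:
$$\Pi^{\mathrm{ad}}=\sum_{\sigma\in\mathcal S_N}\pi_\sigma\Pi_\sigma,\qquad\pi_\sigma\propto\exp\big(-\delta(\sigma)^{-d}\big).$$

\begin{thm}\label{thm:upper}
Let $1<s_-\le s\le s_+$ and $M>0$, and let $A$ be large enough in terms of $M$ and $s_+$. For $\Pi=\Pi_s$ and for $\Pi=\Pi^{\mathrm{ad}}$,
$$\sup_{f_0\in\F_s(M)}\E_{f_0}\int\|f-f_0\|_2^2\,d\Pi(f|X^N)\lesssim\eta_N^2 .$$
Consequently the posterior mean is minimax optimal, and for large $N$,
$$\inf_{\widehat f}\sup_{f\in\F_s(M)}\big(\E_f\|\widehat f-f\|_2^2\big)^{1/2}\simeq\eta_N.$$
\end{thm}

\section{A general contraction theorem}\label{sec:general}

We first compare information distances with norms of $w-w_0$. Define
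$$\HH_{w,w_0}(x)^2=\int_\O\Big(\sqrt{p_{D,w}(x,y)}-\sqrt{p_{D,w_0}(x,y)}\Big)^2dy,\qquad
\Lambda_i(w)=\prod_{j=1}^i\frac{p_{D,w}}{p_{D,w_0}}(X_{(j-1)D},X_{jD}),$$
and, with $\hat v$ the unitary Fourier transform,
$$|v|_D=\min\big(\|v\|_\infty,\,D^{-1/2}\|v\|_{B^{-1}_{\infty1}}\big),\qquad
\|v\|_{k,D}^2=\int_{\R^d}(1+D|\xi|^2)^k|\hat v(\xi)|^2d\xi .$$
In the next three results, $0<D\le1$ and $w,w_0\in\W(R)$ are arbitrary. The constants depend only on $R$, $\alpha$ and the fixed objects of Section \ref{sec:setup}.

\begin{thm}[Information upper bound]\label{thm:forward}
For all $x,y\in\O$,
\begin{equation}\label{eq:forward}
\Big(\sqrt{p_{D,w}(x,y)}-\sqrt{p_{D,w_0}(x,y)}\Big)^2\lesssim|w-w_0|_D^2\,G_D(x-y).
\end{equation}
In particular, $\|\HH_{w,w_0}\|_\infty\lesssim|w-w_0|_D$. Moreover, for some $\lambda>0$ and all $N$,
\begin{equation}\label{eq:renyi}
\E_{w_0}\big[\Lambda_N(w)^{-\lambda}\big]\le\exp\big(CN|w-w_0|_D^2\big).
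\end{equation}
\end{thm}

\begin{thm}[Stability]\label{thm:stab}
With $\|\cdot\|_{HS}$ the Hilbert--Schmidt norm on $L^2(\O)$,
$$\|w-w_0\|_{-1,D}\lesssim\|f-f_0\|_{-1,D}\lesssim D^{d/4}\|P_{D,f}-P_{D,f_0}\|_{HS}\lesssim\|\HH_{w,w_0}\|_2 .$$
\end{thm}

For fixed $D$ this is Lipschitz stability in $H^{-1}$, a converse to the bound of \cite{Nickl} mentioned above. When the observations do not fill $\O$ at scale $\sqrt D$, we use a local estimate in its place.

\begin{prop}\label{prop:local}
There is $c_0>0$ with the following property. If $1\le L\le c_0D^{-1/2}$ and $B(x,L\sqrt D)\subseteq\O_1$, then $v=w-w_0$ satisfies
$$|v(x)|\lesssim\HH_{w,w_0}(x)+\sup_{|z-x|<L\sqrt D}|v(z)-v(x)|+e^{-cL^2}.$$
\end{prop}

The definition \eqref{eq:delta} of $\delta$ is made so that
\begin{equation}\label{eq:eps}
\eps:=\delta^s\min(1,\delta/\sqrt D)\qquad\text{satisfies}\qquad N\eps^2=\delta^{-d}=:n .
\end{equation}
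Note that $N^{d/(2s+d+2)}\le n\le N$. Let $q\in\{2,\infty\}$ and $s>1+\alpha+d/q$. Among the series $v=\sum_l\sum_{k\in I_l}v_{lk}\psi_{lk}$, consider the two balls and the box
\begin{gather*}
\BB_\infty=\{v:b_l(v)\le2^{-ls}\ \forall l\},\qquad\BB_2=\Big\{v:\sum_{l,k}2^{2ls}v_{lk}^2\le1\Big\},\\
\UU=\{v:b_l(v)\le\delta^s\beta_l\ \forall l\},\qquad\beta_l=\min\big((2^l\delta)^2,(2^l\delta)^{-1-\alpha}\big).
\end{gather*}
The sets $\UU$ and $\BB_q$ are bounded in $\C^{1+\alpha}$, because $2^{l(1+\alpha)}b_l(v)\le1$ on them. Summing geometric series gives
\begin{equation}\label{eq:box}
\|v\|_\infty\lesssim\delta^s,\qquad\|v\|_{B^{-1}_{\infty1}}\lesssim\delta^{s+1},\qquad|v|_D\lesssim\eps\qquad(v\in\UU).
\end{equation}

\begin{thm}[General contraction theorem]\label{thm:general}
Let $q\in\{2,\infty\}$, $s>1+\alpha+d/q$ and $R_0>0$. Let $w_0\in R_0\BB_q$ be supported in $\overline{\O_0}$, and let $\Pi=\Pi_N$ be priors for $w$ carried by $\bigcup_R\W(R)$. Suppose that
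\begin{itemize}
\item[(i)] $\Pi\big(w\in\W(R_0):|w-w_0|_D\le R_0\eps\big)\ge e^{-R_0n}$ for large $N$;
\item[(ii)] for every $K>0$ there is $R>0$ such that $\Pi\big(w\notin R(\UU+\BB_q)\big)\le e^{-Kn}$ for large $N$.
\end{itemize}
Then there are a constant $M$ and random variables $Z_N\geq0$, with $\E_{f_0}Z_N^2\lesssim\eta_N^2$, such that the following holds for large $N$. With $\PP_{f_0}$-probability at least $1-1/N$, the posterior gives mass at least $1-1/N$ to the set where
$$\begin{cases}\|f-f_0\|_2\le MZ_N&\text{if }q=\infty,\\
\|f-f_0\|_1\le MZ_N\ \text{ and }\ \|f-f_0\|_2\le M\tilde\eta_N&\text{if }q=2.\end{cases}$$
All constants depend on $w_0$ only through $R_0$.
\end{thm}

\section{Discussion}

\subsection{The three rates}
By Theorems \ref{thm:forward} and \ref{thm:stab}, a perturbation of $f$ at spatial scale $r$ is damped in the data by the factor $\min(1,r/\sqrt D)$. Balancing bias and variance leads to \eqref{eq:eps} and to the first two rates in \eqref{eq:phases}. For $d\ge3$, the particle needs a time of order $r^{2-d}$ to hit a given ball of radius $r$. Features smaller than $\rho$ are therefore missed however densely the path is sampled.

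The risk bound $N^{-s/(2s+d)}$ for the least squares estimator in \cite[Section 3]{HR} is stated for all $a\in(1/2,1)$. Its proof, however, uses an exponential inequality that requires $a<(2s-d)/(2s+d)$. Theorem \ref{thm:lower} shows that for $d\ge3$ an upper restriction on $a$ cannot be avoided.

\subsection{What is not proved}
We have not removed the logarithm in $\tilde\eta_N$ from the $L^2$-bound for Gaussian priors in the third range. It arises because a Sobolev ball contains functions concentrated in the largest hole left by the path. The same difference between $L^2$ and weaker losses occurs in approximation from random points \cite{KS}. We do not know whether the Gaussian posterior really loses this factor.

We also do not treat diffusivities that are unknown up to $\partial\O$, smoothness $s\le1$, or horizons $T$ that grow more slowly than every power of $N$.

\section{Heat kernel estimates}\label{sec:heat}

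In Sections \ref{sec:heat}--\ref{sec:stab}, all diffusivities belong to $\Phi(\W(R))$, and we drop the index $f$ when possible. We use two classical facts. For $x,x',y\in\overline\O$ and $0<t\le4$,
\begin{equation}\label{eq:gauss}
c\,t^{-d/2}e^{-C|x-y|^2/t}\le p_t(x,y)\le CG_t(x-y),
\end{equation}
and for $0<t<t'\le4$,
\begin{equation}\label{eq:harnack}
p_t(x,y)\le p_{t'}(x',y)\exp\Big(C\frac{t'}t+C\frac{|x-x'|^2}{t'-t}\Big).
\end{equation}
These are the Gaussian bounds and the parabolic Harnack inequality for the Neumann heat kernel of a bounded convex domain. The kernel is continuous on $\overline\O\times\overline\O$, and the constants depend only on $\O$ and on upper and lower bounds for $f$. See \cite{Sturm,GSC}, and \cite[Section 5.4]{SC} for the chained form \eqref{eq:harnack}.

Write $t^+=1.01\,t$. Derivatives of $p_t$ are controlled by the kernel at time $t^+$.

\begin{lem}\label{lem:deriv}
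There is $\kappa>0$ such that for $0<t\le1$, $z\in\O_2$, $y\in\O$ and $B=B(z,\kappa\sqrt t)$,
\begin{equation}\label{eq:deriv}
\sum_{j=1,2}t^{j/2}\|\nabla^jp_t(\cdot,y)\|_{L^\infty(B)}+t^{1+\alpha/2}[\nabla^2p_t(\cdot,y)]_{\alpha,B}\lesssim p_{t^+}(z,y)\lesssim G_t(z-y).
\end{equation}
Moreover, for $\phi\in\C_c^\infty(\O)$ and $j=1,2$,
\begin{equation}\label{eq:approx}
\|\nabla^j(P_t\phi-\phi)\|_{L^\infty(\O_2)}\lesssim t^{1+(\alpha-j)/2}[\LL\phi]_\alpha .
\end{equation}
\end{lem}

\begin{proof}
Take $\kappa=\frac14\min(1,\mathrm{dist}(\O_2,\partial\O))$. The function $u=p_\cdot(\cdot,y)$ solves $\partial_tu=f\Delta u+\nabla f\cdot\nabla u$, whose coefficients are bounded in $\C^\alpha$. After parabolic rescaling, the interior Schauder estimate \cite[Theorems III.12.1 and IV.10.1]{LSU} bounds the left side of \eqref{eq:deriv} by a constant times the supremum of $u$ over $[t/2,t]\times B(z,2\kappa\sqrt t)$. By \eqref{eq:harnack}, this supremum is $\lesssim p_{t^+}(z,y)$.

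Next let $g=\LL\phi$. Since $\int p_\tau(z,y)dy=1$ for all $z$, we have for $z\in\O_2$
$$|\nabla^jP_\tau g(z)|=\Big|\int\nabla_z^jp_\tau(z,y)\,(g(y)-g(z))\,dy\Big|\lesssim\tau^{(\alpha-j)/2}[g]_\alpha .$$
Inserting this in $P_t\phi-\phi=\int_0^tP_\tau g\,d\tau$ gives \eqref{eq:approx}.
\end{proof}

We shall have to divide $p_{D^+}$ by $\sqrt{p_D}$. The bounds \eqref{eq:gauss} do not suffice for this, because their two exponents differ. Analyticity in time supplies what is missing.

\begin{lem}\label{lem:backward}
For $0<D\le1$ and $x,y\in\O$, we have $p_{D^+}(x,y)\lesssim D^{-d/8}p_D(x,y)^{3/4}$.
\end{lem}

\begin{proof}
By the eigenfunction expansion, $F(\tau)=D^{d/2}p_{\tau D}(x,y)$ extends holomorphically to $\mathrm{Re}\,\tau>0$. For $\mathrm{Re}\,\tau\ge1/2$, the Cauchy--Schwarz inequality gives
$$|F(\tau)|\le D^{d/2}\big(p_{D/2}(x,x)p_{D/2}(y,y)\big)^{1/2}\le C.$$
On the segment $[1/2,1]$ we have $|F|\le CF(1)$ by \eqref{eq:harnack}. In the disc $|\tau-1|<1/2$ slit along this segment, the harmonic measure of the circle seen from $1.01$ is $\omega=\frac4\pi\arctan\sqrt{0.02}<\frac14$. Since $\log|F|$ is subharmonic, $F(1.01)\lesssim F(1)^{1-\omega}\lesssim F(1)^{3/4}$.
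\end{proof}

Finally we record Duhamel's formula,
\begin{equation}\label{eq:duhamel}
p_{D,f}(x,y)-p_{D,f_0}(x,y)=-\int_0^D\!\!\int(f-f_0)(z)\,\nabla_zp_{t,f}(x,z)\cdot\nabla_zp_{D-t,f_0}(z,y)\,dz\,dt .
\end{equation}
It follows by differentiating $t\mapsto\int p_{t,f}(x,z)p_{D-t,f_0}(z,y)dz$ on $(0,D)$. The integral converges absolutely by \eqref{eq:deriv}, since $f-f_0$ is supported in $\overline{\O_0}$.

\section{Proof of Theorem \ref{thm:forward}: the information upper bound}

\noindent\textit{Step 1: Differentiating the kernel.} Let $v=w-w_0$. For $\theta\in[0,1]$ put $w_\theta=w_0+\theta v\in\W(R)$ and $p^\theta_t=p_{t,w_\theta}$. By \eqref{eq:duhamel} and \eqref{eq:deriv}, $\|p_t^{\theta'}-p_t^\theta\|_\infty\lesssim t^{-d/2}|\theta'-\theta|$. Together with the bound on second derivatives in \eqref{eq:deriv}, this shows that $\nabla_zp^{\theta'}_t(x,z)\to\nabla_zp_t^\theta(x,z)$ on $\O_2$ as $\theta'\to\theta$. Dominated convergence in \eqref{eq:duhamel} now gives, for fixed $x,y$,
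$$\partial_\theta p^\theta_D(x,y)=-\int_0^D\!\!\int v\,\Xi_t\,dz\,dt,\qquad
\Xi_t(z)=\Phi'(w_\theta(z))\,\nabla_zp^\theta_t(x,z)\cdot\nabla_zp^\theta_{D-t}(z,y).$$

\noindent\textit{Step 2: Bounding the derivative.} Put $r=\sqrt{t\wedge(D-t)}\leq 1$ and
$$\Gamma_t(z)=\frac{p^\theta_{t^+}(x,z)\,p^\theta_{(D-t)^+}(z,y)}{\sqrt{t(D-t)}},\qquad\text{so that}\qquad\int_\O\Gamma_t=\frac{p^\theta_{D^+}(x,y)}{\sqrt{t(D-t)}}$$
by the Chapman--Kolmogorov equation. By \eqref{eq:deriv} and the product rule,
\begin{equation}\label{eq:Xi}
|\Xi_t(z)|+r^{1+\alpha}[\nabla\Xi_t]_{\alpha,B(z,\kappa r)}\lesssim\Gamma_t(z),\qquad z\in\O_2 .
\end{equation}
The first term gives $|\partial_\theta p_D^\theta|\lesssim\|v\|_\infty p^\theta_{D^+}$ at once. For the other norm in $|v|_D$, we claim that
\begin{equation}\label{eq:level}
\sum_{k\in I_l}2^{-ld/2}|\langle\Xi_t,\psi_{lk}\rangle|\lesssim\min\big(1,(2^{-l}/r)^{1+\alpha}\big)\int_\O\Gamma_t .
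\end{equation}
The bound with $1$ holds because $\sum_k2^{-ld/2}|\psi_{lk}|\lesssim1$. It settles the cases $l=J_0$ and $\mathrm{diam}(E_{lk})\geq\kappa r$, in which $2^{-l}/r\gtrsim1$. Otherwise, subtract from $\Xi_t$ its first order Taylor polynomial at any $z\in E_{lk}$. The vanishing moments of $\psi_{lk}$ and \eqref{eq:Xi} give
$$2^{-ld/2}|\langle\Xi_t,\psi_{lk}\rangle|\lesssim2^{-ld}(2^{-l}/r)^{1+\alpha}\,\Gamma_t(z).$$
Average over $z\in E_{lk}$ and sum over $k$. The cubes $E_{lk}$ have bounded overlap, so \eqref{eq:level} follows.

Since $\alpha>0$,
$$\int_0^D\frac{\min(1,(2^{-l}/r)^{1+\alpha})}{\sqrt{t(D-t)}}\,dt\lesssim\frac1{\sqrt D}\int_0^\infty\min\big(1,(2^{-l}/\sqrt t)^{1+\alpha}\big)\frac{dt}{\sqrt t}\lesssim\frac{2^{-l}}{\sqrt D}.$$
Expanding $v$ in wavelets therefore yields $|\partial_\theta p_D^\theta|\lesssim D^{-1/2}\|v\|_{B^{-1}_{\infty1}}p^\theta_{D^+}$. By Lemma \ref{lem:backward} and \eqref{eq:gauss},
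$$\Big|\partial_\theta\sqrt{p^\theta_D(x,y)}\Big|\lesssim|v|_D\,D^{-d/8}p_D^\theta(x,y)^{1/4}\lesssim|v|_D\,G_D(x-y)^{1/2}.$$
Integration over $\theta$ proves \eqref{eq:forward}.

\medskip
\noindent\textit{Step 3: Negative moments.} For $0<\lambda\le1$ and $u\ge0$,
$$u^{1+\lambda}-1-(1+\lambda)(u-1)\le C(\sqrt u-1)^2(1+u^\lambda).$$
Apply this with $u=p_0/p$, where $p=p_{D,w}(x,\cdot)$ and $p_0=p_{D,w_0}(x,\cdot)$, and integrate against $p$. By \eqref{eq:gauss}, $u\lesssim e^{C|x-y|^2/D}$. Hence for $\lambda$ small enough,
$$\int p_0\,(p_0/p)^\lambda\,dy\le1+C|v|_D^2\int G_D(x-y)e^{C\lambda|x-y|^2/D}dy\le1+C|v|_D^2,$$
uniformly in $x$. The Markov property gives \eqref{eq:renyi}.\qed

\section{Proofs of Theorem \ref{thm:stab} and Proposition \ref{prop:local}: stability}\label{sec:stab}

Let $h=f-f_0$ and $v=w-w_0$. Then $h=m_0v$, where $m_0=\int_0^1\Phi'(w_0+\theta v)d\theta$ is Lipschitz and bounded above and away from zero. Fix cut-off functions with values in $[0,1]$: $\zeta_1\in\C_c^\infty(\O_2)$, equal to $1$ on $\O_1$, and $\zeta_2\in\C_c^\infty(\O)$, equal to $1$ on $\O_2$. We write $P_t$ and $P_t^0$ for the semigroups of $f$ and $f_0$.

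\subsection{Proof of Theorem \ref{thm:stab}}

The last inequality of the theorem holds because $(p-p_0)^2\lesssim D^{-d/2}(\sqrt p-\sqrt{p_0})^2$ for the two kernels at time $D$, by \eqref{eq:gauss}.

\medskip
\noindent\textit{Step 1: A multiplier bound.} Let $g=(1-D\Delta)^{-1}h$ on $\R^d$ and $\varrho=g^2+D|\nabla g|^2$, so that $\int\varrho=\|h\|_{-1,D}^2$. For a bounded Lipschitz function $m$ and $\varphi\in H^1(\R^d)$,
$$\int hm\varphi=\int\big(gm\varphi+D\nabla g\cdot\nabla(m\varphi)\big).$$
The Cauchy--Schwarz inequality and duality give
\begin{equation}\label{eq:mult}
\|hm\|_{-1,D}^2\lesssim\int\varrho\,\big(|m|^2+D|\nabla m|^2\big).
\end{equation}
The choice $m=1/m_0$ proves the first inequality of the theorem.

Define $S\phi=\nabla\cdot(h\nabla\phi)$. Since $\|\nabla\cdot F\|_{-2,D}\le D^{-1/2}\|F\|_{-1,D}$, the choices $m=\zeta_1\partial_i\phi$ give
\begin{equation}\label{eq:S}
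\|S\phi\|_{-2,D}^2\lesssim D^{-2}\int_{\O_2}\varrho\,\big(D|\nabla\phi|^2+D^2|\nabla^2\phi|^2\big).
\end{equation}

\noindent\textit{Step 2: Reduction to a quadratic form in $h$.} Let $(\lambda_j,e_j)$ and $(\mu_k,u_k)$ be orthonormal eigensystems of $-\LL_f$ and $-\LL_{f_0}$. Then $(\mu_k-\lambda_j)\langle u_k,e_j\rangle=\langle Su_k,e_j\rangle$. As in \cite{Nickl,ABJN}, it follows that
$$\langle(P_D-P_D^0)u_k,e_j\rangle=(e^{-D\lambda_j}-e^{-D\mu_k})\langle u_k,e_j\rangle=D\langle Su_k,e_j\rangle\int_0^1e^{-D(t\lambda_j+(1-t)\mu_k)}dt .$$
The last integral is at least $e^{-D\mu_k}/(1+D\lambda_j)$. Hence
$$\|P_D-P_D^0\|_{HS}^2\ge D^2\sum_ke^{-2D\mu_k}\|(1-D\LL_f)^{-1}Su_k\|_2^2 .$$
If $F\in L^2$ is supported in $\overline{\O_0}$ and $\varphi\in\C_c^\infty(\R^d)$, then
$$|\langle F,\varphi\rangle|=\big|\big\langle(1-D\LL_f)^{-1}F,(1-D\LL_f)(\zeta_1\varphi)\big\rangle\big|\lesssim\|(1-D\LL_f)^{-1}F\|_2\,\|\varphi\|_{2,D}.$$
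Applying this to $F=Su_k$, we obtain
\begin{equation}\label{eq:Psi}
\|P_D-P^0_D\|_{HS}^2\gtrsim D^2\Psi(1),\qquad\Psi(\tau):=\sum_ke^{-2\tau D\mu_k}\|Su_k\|_{-2,D}^2 .
\end{equation}
It remains to show that $\Psi(1)\gtrsim Y:=D^{-2-d/2}\|h\|_{-1,D}^2$.

\medskip
\noindent\textit{Step 3: An upper bound for $\Psi$.} For $z\in\O_2$, $t\le1$ and $j=1,2$, Parseval's identity and \eqref{eq:deriv} give
$$\sum_ke^{-2t\mu_k}|\nabla^ju_k(z)|^2=\int|\nabla^j_zp_{t,f_0}(z,y)|^2dy\lesssim t^{-j-d/2}.$$
With \eqref{eq:S}, this shows that
\begin{equation}\label{eq:Psiup}
\Psi(\tau)\lesssim\tau^{-2-d/2}\,Y,\qquad0<\tau\le1 .
\end{equation}

\noindent\textit{Step 4: A lower bound for small $\tau$.} We test against the plane waves $\phi_\xi(z)=\zeta_1(z)e^{i\xi\cdot z}$, with $\xi$ in $\Omega=\{|\xi|\le D^{-1/2}\}$. The number $\Psi(\tau)$ is the squared Hilbert--Schmidt norm of $K=SP^0_{\tau D}$, viewed as a map from complex $L^2(\O)$ to $(H^{-2},\|\cdot\|_{-2,D})$. If $(\varphi_i)$ is an orthonormal basis of the latter space, Plancherel's theorem gives
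\begin{equation}\label{eq:bessel}
\int_{\R^d}\|K\phi_\xi\|_{-2,D}^2\,d\xi=(2\pi)^d\sum_i\|\zeta_1K^*\varphi_i\|_2^2\le(2\pi)^d\Psi(\tau).
\end{equation}

Since $\zeta_1=1$ near the support of $h$, the Fourier transform of $S\phi_\xi$ is $\omega\mapsto-(\xi\cdot\omega)\hat h(\omega-\xi)$. Therefore
$$\int_\Omega\|S\phi_\xi\|_{-2,D}^2\,d\xi=D^{-2-d/2}\int|\hat h(\omega)|^2\,\Theta(\sqrt D\omega)\,d\omega,\qquad
\Theta(\omega)=\int_{|\xi|\le1}\frac{(|\xi|^2+\xi\cdot\omega)^2}{(1+|\xi+\omega|^2)^2}\,d\xi .$$
The denominator is $\lesssim(1+|\omega|^2)^2$. The cross term in the numerator is odd in $\xi$, so the numerator has integral $\simeq1+|\omega|^2$. Thus $\Theta(\omega)\gtrsim(1+|\omega|^2)^{-1}$, and
$$\int_\Omega\|S\phi_\xi\|_{-2,D}^2\,d\xi\gtrsim Y.$$

For $\xi\in\Omega$ we have $[\LL_{f_0}\phi_\xi]_\alpha\lesssim D^{-1-\alpha/2}$. By \eqref{eq:approx}, $D^{j/2}|\nabla^j(P^0_{\tau D}\phi_\xi-\phi_\xi)|\lesssim\tau^{\alpha/2}$ on $\O_2$ for $j=1,2$. Hence \eqref{eq:S} gives
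$$\int_\Omega\|K\phi_\xi-S\phi_\xi\|_{-2,D}^2\,d\xi\lesssim\tau^\alpha Y .$$
By the last two displays and \eqref{eq:bessel}, there is a constant $\tau_0\in(0,1)$ with $\Psi(\tau_0)\gtrsim Y$.

\medskip
\noindent\textit{Step 5: Log-convexity.} Choose $\vartheta\in(0,1)$ with $\tau_0=\vartheta\tau_0/2+(1-\vartheta)$. By H\"older's inequality and \eqref{eq:Psiup},
$$Y\lesssim\Psi(\tau_0)\le\Psi(\tau_0/2)^\vartheta\,\Psi(1)^{1-\vartheta}\lesssim Y^\vartheta\,\Psi(1)^{1-\vartheta}.$$
So $\Psi(1)\gtrsim Y$, and \eqref{eq:Psi} gives the middle inequality of the theorem.\qed

\subsection{Proof of Proposition \ref{prop:local}}

Let $B=B(x,L\sqrt D)$, $\phi(y)=\zeta_2(y)|y-x|^2$ and $\phi_t=P^0_{D-t}\phi$. By the Cauchy--Schwarz inequality and \eqref{eq:gauss},
\begin{equation}\label{eq:test}
|(P_D-P_D^0)\phi(x)|\lesssim\HH_{w,w_0}(x)\Big(\int|y-x|^4G_D(y-x)\,dy\Big)^{1/2}\lesssim D\,\HH_{w,w_0}(x).
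\end{equation}
On the other hand, \eqref{eq:duhamel} gives
$$(P_D-P^0_D)\phi(x)=-\int_0^D\!\!\int h(z)\,\nabla_zp_{t,f}(x,z)\cdot\nabla\phi_t(z)\,dz\,dt .$$
Since $[\LL_{f_0}\phi]_\alpha\lesssim1$, \eqref{eq:approx} shows that on $\O_2$,
$$\nabla\phi_t(z)=2(z-x)+O(\sqrt D),\qquad\Delta\phi_t(z)=2d+O(D^{\alpha/2}).$$

Split $h=h(x)\zeta_1+\tilde h$. The function $\nabla\cdot(\zeta_1\nabla\phi_t)$ is bounded and equals $\Delta\phi_t$ on $B$, and $p_{t,f}(x,\cdot)$ has mass $O(e^{-cL^2})$ outside $B$. After an integration by parts, the contribution of $h(x)\zeta_1$ is therefore
$$h(x)\int_0^D\!\!\int p_{t,f}(x,z)\,\nabla\cdot(\zeta_1\nabla\phi_t)(z)\,dz\,dt=Dh(x)\big(2d+O(D^{\alpha/2})\big)+O(De^{-cL^2}).$$
By \eqref{eq:deriv}, the contribution of $\tilde h$ is at most a constant times
$$\int_0^Dt^{-1/2}\int G_t(z-x)\big(|z-x|+\sqrt D\big)|\tilde h(z)|\,dz\,dt\lesssim D\Big(\sup_B|h-h(x)|+e^{-cL^2}\Big).$$
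As $D\le c_0^2$, comparison with \eqref{eq:test} gives, for small $c_0$,
$$|h(x)|\lesssim\HH_{w,w_0}(x)+\sup_B|h-h(x)|+e^{-cL^2}.$$
Finally, $|h(x)|\simeq|v(x)|$, and $|h(z)-h(x)|\lesssim|v(z)-v(x)|+c_0|v(x)|$ for $z\in B$. The last term is absorbed when $c_0$ is small.\qed

\section{Proofs of posterior contraction results}

We need two lemmas, both proved in the appendix. The first counts visits to a set. Its capacity factor $\mathfrak c(r)$ is familiar from variance bounds for occupation times, see for instance \cite{DR}. Let
$$\nu(E)=\#\{0\le i\le N-2:X_{iD}\in E\},\qquad
\mathfrak c(r)=\begin{cases}r^{d-2}&\text{if }d\ge3,\\ 1/\log(e/r)&\text{if }d\le2.\end{cases}$$

\begin{lem}\label{lem:occ}
Given $R$ and $c_1>0$, there are $c_*,c>0$ such that the following holds for large $N$. If $w_0\in\W(R)$ and $E\subseteq\O$ is a Borel set of volume $|E|=r^d$ with $r\ge c_1\sqrt D$, then
$$\PP_{w_0}\big(\nu(E)<c_*N|E|\big)\le e^{-cT\mathfrak c(r)}.$$
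\end{lem}

\begin{lem}\label{lem:entropy}
\begin{itemize}
\item[(a)] If $s>1+\alpha+d/q$, then $\BB_q$ is covered by $e^{Cn}$ translates of $\UU$.
\item[(b)] Let $s>1+\alpha+d/2$, and let $W$ be a centred Gaussian random function supported in $\overline{\O_0}$ with $\mathrm{Var}(W_{lk})\lesssim\delta^d2^{-2ls}$. Then $\PP(W\in\UU)\ge e^{-Cn}$.
\end{itemize}
\end{lem}

\subsection{Proof of Theorem \ref{thm:general}: the general contraction theorem}

All probabilities are under $\PP_{f_0}$. Each of the finitely many exceptional events below has probability $o(1/N)$.

\medskip
\noindent\textit{Step 1: Evidence and sieve.} Let $\Pi'$ be the prior conditioned on the set in (i). By Jensen's inequality, \eqref{eq:renyi} and \eqref{eq:eps},
$$\E\Big(\int\Lambda_N\,d\Pi'\Big)^{-\lambda}\le\int\E[\Lambda_N^{-\lambda}]\,d\Pi'\le e^{Cn}.$$
So there is a constant $K_0$ such that $\int\Lambda_Nd\Pi\ge e^{-K_0n}$ with probability at least $1-e^{-n}$.

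Take $R$ from (ii) with $K=K_0+2$. Let $\mathcal A$ be the set of $w\in R(\UU+\BB_q)$ supported in $\overline{\O_0}$, so that $\mathcal A\subseteq\W(CR)$. Since $\E\Lambda_N(w)=1$, Markov's inequality gives $\int_{\mathcal A^c}\Lambda_Nd\Pi\le e^{-(K_0+1)n}$ with probability at least $1-e^{-n}$. On these two events, $\Pi(\mathcal A^c|X^N)\le e^{-n}$.

\medskip
\noindent\textit{Step 2: Contraction in the empirical Hellinger distance.} By Lemma \ref{lem:entropy}(a), $\mathcal A$ has a Borel partition into at most $e^{Cn}$ cells $\mathcal A_j$, each contained in a translate of $2R\,\UU$. Discard the cells of prior mass zero, pick $w_j\in\mathcal A_j$, and put
$$\HH_j=\HH_{w_j,w_0},\qquad\Sigma_j=\sum_{i=0}^{N-1}\HH_j(X_{iD})^2 .$$
By \eqref{eq:box} and Theorem \ref{thm:forward}, every $w\in\mathcal A_j$ satisfies
\begin{equation}\label{eq:cell}
\|w-w_j\|_\infty\lesssim\delta^s,\qquad\|\HH_{w,w_j}\|_\infty\lesssim\eps .
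\end{equation}

Following \cite{Walker}, let $L_i=\int_{\mathcal A_j}\Lambda_id\Pi$. With $x=X_{(i-1)D}$, we have $L_i/L_{i-1}=\bar p(X_{iD})/p_{D,w_0}(x,X_{iD})$. Here $\bar p$ is a mixture of the densities $p_{D,w}(x,\cdot)$, $w\in\mathcal A_j$, with weights determined by the past. Hellinger balls are convex, so $\bar p$ is within $C\eps$ of $p_{D,w_j}(x,\cdot)$. Its squared Hellinger distance to $p_{D,w_0}(x,\cdot)$ is thus at least $\frac12\HH_j(x)^2-C\eps^2$, and
$$\E\big[\sqrt{L_i/L_{i-1}}\,\big|\,X_0,\dots,X_{(i-1)D}\big]\le\exp\big(-\tfrac14\HH_j(x)^2+C\eps^2\big).$$
Iterating gives $\E[\sqrt{L_N}\,e^{\Sigma_j/4}]\le e^{Cn}$. By Markov's inequality and a union bound, with probability at least $1-e^{-n}$,
$$\int_{\mathcal A_j}\Lambda_N\,d\Pi\le e^{Cn-\Sigma_j/2}\qquad\text{for all }j.$$
For a large constant $C_1$, the cells with $\Sigma_j>C_1n$ then have total posterior mass at most $e^{-n}$.

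On $\mathcal A$ we have $|f-f_0|\lesssim|w-w_0|$. In view of \eqref{eq:cell}, it remains to bound
$$v=w_j-w_0\in(R+R_0)(\UU+\BB_q)$$
simultaneously for all $j$ with $\Sigma_j\le C_1n$. We distinguish two cases.

\medskip
\noindent\textit{Step 3: The case $D\ge N^{-2/(s+d)}$.} Write $P^0=P_{D,f_0}$. Since $0\le\HH_j^2\le2$ and $e^{-u}\le1-u/3$ on $[0,2]$, we have $P^0e^{-\HH_j^2}\le\exp(-\frac13P^0\HH_j^2)$. Hence
$$\E\exp\Big(\frac13\sum_{i=0}^{N-2}(P^0\HH_j^2)(X_{iD})-\Sigma_j\Big)\le1 .$$
By a union bound, with probability at least $1-e^{-n}$,
\begin{equation}\label{eq:smooth}
\int_\O\HH_j(y)^2\sum_{i=0}^{N-2}p_{D,f_0}(X_{iD},y)\,dy\le3\Sigma_j+Cn\qquad\text{for all }j .
\end{equation}

Cover $\O$ by $O(D^{-d/2})$ sets $E=B(y,\sqrt D)\cap\O$ with $y\in\O$. Each has volume $\simeq D^{d/2}$. In the present case $T\mathfrak c(\sqrt D)$ is at least a positive power of $N$: for $d\ge3$ it equals $ND^{d/2}\ge N^{s/(s+d)}$, and for $d\le2$ it is $\gtrsim N^{1-\bar a}/\log N$. By Lemma \ref{lem:occ}, outside an exceptional event all these sets satisfy $\nu(E)\gtrsim ND^{d/2}$. The lower bound in \eqref{eq:gauss} then shows that the sum in \eqref{eq:smooth} is $\gtrsim N$ for every $y$.

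Thus $\Sigma_j\le C_1n$ implies $\|\HH_j\|_2^2\lesssim n/N=\eps^2$, and Theorem \ref{thm:stab} gives $\|v\|_{-1,D}\lesssim\eps$. The set $\BB_q$ is bounded in $B^s_{2\infty}(\R^d)$, and elements of $\UU$ have $L^2$-norm $\lesssim\delta^s$. Therefore
$$\|v\|_2^2\le(1+D/\delta^2)\|v\|_{-1,D}^2+\int_{|\xi|>1/\delta}|\hat v|^2\lesssim(1+D/\delta^2)\eps^2+\delta^{2s}\lesssim\delta^{2s}.$$
The theorem follows with $Z_N=\delta^s$.

\medskip
\noindent\textit{Step 4: The case $D<N^{-2/(s+d)}$, on a single cube.} Now $\sqrt D\le N^{-\gamma}\delta$ with $\gamma=\frac1{s+d}-\frac1{2s+d}>0$, and $\eps=\delta^s$.

Let $P$ be a polynomial of degree at most $\lfloor s\rfloor$, let $Q$ be a cube of side $r$, and put $\mu=\|P\|_{L^\infty(Q)}$. By scaling and equivalence of norms, $|\nabla P|\lesssim\mu/r$ on $Q$, and $|P|\gtrsim\mu$ at some point of the concentric cube $\frac12Q$. So there is an integer $m=m(d,s)$ with the following property. Among the $m^d$ congruent subcubes of $Q$ there is one, $Q'\subseteq\frac34Q$, on which $|P|\gtrsim\mu$.

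Call a half-open dyadic cube $Q\subset\O_1$ of side $r>\delta/2$ \emph{good} if $\nu(Q')\ge c_*N|Q'|$ for each of its $m^d$ subcubes. By Lemma \ref{lem:occ},
\begin{equation}\label{eq:bad}
\PP(Q\text{ is not good})\lesssim e^{-cT\mathfrak c(r)}.
\end{equation}
Let $Q$ be good. Take for $P$ a best uniform approximation to $v$ on $Q$, with error $e_Q$. Apply Proposition \ref{prop:local} with $L=\log N$ at a point $x$ of the subcube $Q'$ above. For large $N$ the ball $B(x,L\sqrt D)$ lies in $Q$, and we get
$$\mu\lesssim|v(x)|+e_Q\lesssim\HH_j(x)+e_Q+\mu N^{-\gamma}\log N+N^{-1}.$$
Absorb the third term and average the square over the observations in $Q'$. This gives
\begin{equation}\label{eq:cube}
\|v\|_{L^\infty(Q)}\lesssim e_Q+N^{-1}+\HH_Q,\qquad\HH_Q^2:=\frac1{N|Q|}\sum_{i<N:\,X_{iD}\in Q}\HH_j(X_{iD})^2 .
\end{equation}

\noindent\textit{Step 5: The case $D<N^{-2/(s+d)}$, a random partition.} Start from the dyadic cubes of a fixed small side that meet $\overline{\O_0}$. They lie in $\O_1$, and outside an exceptional event they are all good. Repeatedly split a cube into its $2^d$ children if its side exceeds $\delta$ and all its children are good. This ends with a family $\mathcal Q$ of disjoint good cubes, of sides $r_Q>\delta/2$, which covers $\overline{\O_0}$ and does not depend on $j$. Put
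$$Z_N^2=\delta^{2s}+\sum_{Q\in\mathcal Q}|Q|\,r_Q^{2s}.$$
A cube of $\mathcal Q$ with $r_Q>\delta$ has a child that is not good. Summing \eqref{eq:bad} over dyadic $r\le1$ gives
$$\E Z_N^2\lesssim\delta^{2s}+\sum_{r>\delta}r^{2s}e^{-cT\mathfrak c(r)}\lesssim\delta^{2s}+\rho^{2s}\le\eta_N^2 .$$
Only $O(N)$ cubes are involved. So \eqref{eq:bad} and a union bound also show that $\max_Qr_Q\lesssim\delta+\tilde\rho$ outside an exceptional event.

If $\Sigma_j\le C_1n$, then $\sum_Q|Q|\HH_Q^2\le\Sigma_j/N\lesssim\delta^{2s}$. It remains to bound the errors $e_Q$ in \eqref{eq:cube}. Write $v=v_1+v_2$, with $v_1$ in a fixed multiple of $\UU$ and $v_2$ in a fixed multiple of $\BB_q$. By \eqref{eq:box}, $v_1$ contributes $O(\delta^s)$ to $e_Q$.

Suppose $q=\infty$. The levels of $v_2$ with $2^{-l}\le r_Q$ have total supremum norm $\lesssim r_Q^s$. Replacing the other levels by their Taylor polynomials costs $\sum_{2^lr_Q<1}2^{-ls}(2^lr_Q)^{\lfloor s\rfloor+1}\lesssim r_Q^s$. So $e_Q\lesssim\delta^s+r_Q^s$, and \eqref{eq:cube} yields $\|v\|_2\lesssim Z_N$.

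Suppose $q=2$. The Bramble--Hilbert lemma \cite{DS} and the Sobolev embedding, rescaled to $Q$, give
$$e_Q\lesssim\delta^s+r_Q^s|Q|^{-1/2}|v_2|_{H^s(Q)},$$
where $|\cdot|_{H^s(Q)}$ is the top order Sobolev--Slobodeckij seminorm. The cubes are disjoint, so $\sum_Q|v_2|^2_{H^s(Q)}\lesssim1$. By \eqref{eq:cube} and the Cauchy--Schwarz inequality,
$$\|v\|_2\lesssim\delta^s+\max_Qr_Q^s\lesssim\tilde\eta_N,\qquad
\|v\|_1\lesssim\delta^s+\sum_Q|Q|^{1/2}r_Q^s\,|v_2|_{H^s(Q)}\lesssim Z_N .$$
This completes the proof.\qed

\subsection{Proofs of Theorem \ref{thm:GP} and Corollary \ref{cor:examples}: Gaussian priors}

\begin{proof}[Proof of Theorem \ref{thm:GP}]
Choose $\alpha\in(0,1)$ with $s>1+\alpha+d/2$. We verify the hypotheses of Theorem \ref{thm:general} with $q=2$, along the lines of \cite{VZ}. The Gaussian inequalities used below can be found in \cite[Section 2.6]{GN}.

Let $\RK_1$ be the unit ball of $\RK$. By Condition \ref{cond} and the wavelet characterization of $H^s$, we have $\chi\RK_1\subseteq C\BB_2$. In particular, $\chi v_N$ stays in a fixed multiple of $\BB_2$, and by (i) so does its uniform limit $w_0$.

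Let $W=\delta^{d/2}\chi V$. Then
$$\mathrm{Var}(W_{lk})=\delta^d\sup_{v\in\RK_1}\langle\chi v,\psi_{lk}\rangle^2\lesssim\delta^d2^{-2ls}.$$
By Lemma \ref{lem:entropy}(b), the symmetric set $\mathcal V=\{v:\delta^{d/2}\chi v\in\UU\}$ satisfies $\PP(V\in\mathcal V)\ge e^{-C_2n}$ for some $C_2$. The Cameron--Martin inequality gives
$$\PP(W\in\chi v_N+\UU)=\PP(V\in\sqrt n\,v_N+\mathcal V)\ge e^{-n\|v_N\|_\RK^2/2}\,\PP(V\in\mathcal V)\ge e^{-Cn}.$$
On this event $W\in\W(C)$. Also $|W-w_0|_D\lesssim\eps$, by \eqref{eq:box} together with (i) if $D\le\delta^2$, and with (ii) if $D>\delta^2$. This is hypothesis (i) of Theorem \ref{thm:general}.

For $R^2\ge2C_2$, Borell's inequality gives
$$\PP\big(V\notin\mathcal V+R\sqrt n\,\RK_1\big)\le\exp\big(-n(R-\sqrt{2C_2})^2/2\big).$$
Outside this event $W\in\UU+CR\,\BB_2$. This proves hypothesis (ii), and letting $R\to\infty$ shows that the prior is carried by $\bigcup_R\W(R)$. Theorem \ref{thm:general} now gives both claims, since $\PP_{f_0}(MZ_N>M_N\eta_N)\lesssim M_N^{-2}$.
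\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Since $f_0\ge2f_{\min}$, the function $w_0=\Phi^{-1}(f_0)$ has the regularity of $f_0$, and $\chi w_0=w_0$. In case (a), $\RK=H^s(\O)$ with equivalent norms \cite[Chapter 11]{GV}, and we take $v_N=w_0$.

In case (b), $\|v\|_\RK^2=\sum2^{2ls}v_{lk}^2$ on the span of the wavelets used, so Condition \ref{cond} holds. Let $v_N$ be the wavelet expansion of $w_0$ truncated at level $J$. Then $\|v_N\|_\RK\lesssim\|w_0\|_{H^s}$ and $w_0-\chi v_N=\chi(w_0-v_N)$. Multiplication by $\chi$ is bounded on $L^\infty$ and on $B^{-1}_{\infty1}$, and $b_l(w_0)\lesssim2^{-ls}$. This gives (i) and (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}: bounded priors and adaptation}

For $f_0\in\F_s(M)$, the function $w_0$ is supported in $\mathcal K$ and bounded in $\C^s$. We take $A$ so large that $b_l(w_0)\le A2^{-ls}$ for all $l$, and we choose $\alpha\in(0,1)$ with $1+\alpha<s_-$. We verify the hypotheses of Theorem \ref{thm:general} with $q=\infty$.

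Let $L\ge1$ and $\sigma\ge\max(s_-,s-L/\log N)$. Since $\delta\ge1/N$,
\begin{equation}\label{eq:sigma}
2^{-l\sigma}\le e^L2^{-ls}\ \text{ if }2^l\delta\le1,\qquad\quad
2^{-l\sigma}=\delta^\sigma(2^l\delta)^{-\sigma}\le e^L\delta^s\beta_l\ \text{ if }2^l\delta>1 .
\end{equation}
Hence $\Pi_\sigma$ is carried by $Ae^L(\UU+\BB_\infty)$.

Suppose in addition that $s-1/\log N\le\sigma\le s$. Each coefficient of $w_0$ then lies in the range of the corresponding prior coefficient. For $2^l\delta\le1$ and $k\in I_l'$, the event $2^{ld/2}|(w-w_0)_{lk}|\le A\delta^s\beta_l$ has $\Pi_\sigma$-probability at least $(2^l\delta)^{s+2}/(2e)$. For $2^l\delta>1$, the bound $b_l(w-w_0)\le2eA\delta^s\beta_l$ always holds, by \eqref{eq:sigma}. Therefore
\begin{equation}\label{eq:mass}
-\log\Pi_\sigma(w-w_0\in2eA\,\UU)\lesssim\sum_{2^l\delta\le1}2^{ld}\Big(1+\log\frac1{2^l\delta}\Big)\lesssim n .
\end{equation}
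Taking $\sigma=s$ and using \eqref{eq:box}, we obtain both hypotheses for $\Pi_s$.

For $\Pi^{\mathrm{ad}}$, write $n(\sigma)=\delta(\sigma)^{-d}$. By \eqref{eq:delta} and the bounds $N\le N/D\le N^2$,
$$N^{c(s-\sigma)}n\le n(\sigma)\le N^{C(s-\sigma)}n,\qquad s_-\le\sigma\le s.$$
The largest grid point $\sigma_0\le s$ has $n(\sigma_0)\lesssim n$. As $\#\mathcal S_N\lesssim\log N$, we get $\pi_{\sigma_0}\ge e^{-Cn}$, and \eqref{eq:mass} gives (i). The grid points $\sigma<s-L/\log N$ have total weight at most $\#\mathcal S_N\exp(n(\sigma_0)-e^{cL}n)$. This is below $e^{-Kn}$ when $L$ is large, which gives (ii).

Both priors are carried by a bounded subset of $L^\infty$. Theorem \ref{thm:general} therefore yields
$$\E_{f_0}\int\|f-f_0\|_2^2\,d\Pi(f|X^N)\lesssim\E_{f_0}Z_N^2+N^{-1}\lesssim\eta_N^2,$$
uniformly in $f_0\in\F_s(M)$. Jensen's inequality transfers the bound to the posterior mean, and Theorem \ref{thm:lower} gives the matching lower bound.\qed

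\section{Appendix}

\subsection{Proof of Theorem \ref{thm:lower}: the minimax lower bound}

For large $l$, choose a set $I$ of $\simeq2^{ld}$ indices for which the cubes $E_{lk}$ are disjoint and contained in $\mathcal K$. For $\omega\in\{0,1\}^I$, let
$$w_\omega=\gamma\,2^{-l(s+d/2)}\sum_{k\in I}\omega_k\psi_{lk},\qquad f_\omega=\Phi(w_\omega).$$
Then $\|w_\omega\|_{\C^s}+\|w_\omega\|_{H^s}\lesssim\gamma$. So every $f_\omega$ belongs to the class in the theorem if $\gamma>0$ is a small constant. Moreover,
\begin{equation}\label{eq:sep}
\|f_\omega-f_{\omega'}\|_{L^1(E_{lk})}\gtrsim\gamma\,2^{-l(s+d)}\qquad\text{if }\omega_k\ne\omega'_k .
\end{equation}

\noindent\textit{Step 1: The term $\delta^s$.} Take $2^{-l}\simeq\delta$, so that $|w_\omega|_D\lesssim\gamma\eps$. Apply \eqref{eq:renyi}, with some $\alpha<\min(1,s-1)$, and Jensen's inequality. The Kullback--Leibler divergence of the law of $X^N$ under $f_\omega$ from its law under $f=1$ is then $\lesssim\gamma^2N\eps^2\lesssim\gamma^2\#I$.

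The Varshamov--Gilbert bound provides at least $2^{\#I/8}$ vectors $\omega$ at mutual Hamming distance at least $\#I/8$. By \eqref{eq:sep}, the corresponding $f_\omega$ are $c\gamma\delta^s$-separated in $L^1$. For small $\gamma$, Fano's method \cite[Theorem 2.5]{Tsybakov} bounds the minimax risk below by a multiple of $\delta^s$.

\medskip
\noindent\textit{Step 2: The term $\rho^s$, for $d\ge3$.} Put $r=2^{-l}$, and let $\tau$ be the hitting time of $E=E_{lk}$ by the continuous path. By \eqref{eq:gauss}, $\int_Ep_t(x,y)dy\ge c$ for $x\in E$ and $t\in[r^2,2r^2]$. The strong Markov property and stationarity give
$$c\,r^2\,\PP_{f_\omega}(\tau\le T)\le\E_{f_\omega}\int_0^{T+2}\mathbf 1_E(X_t)\,dt\lesssim Tr^d .$$
We can thus choose $l$ with $r\simeq\rho$ and $\PP_{f_\omega}(\tau\le T)\le1/2$ for all $\omega$ and $k$.

Let $\omega$ and $\omega'$ differ only in coordinate $k$. The coefficients of \eqref{eq:sde} for $f_\omega$ and $f_{\omega'}$ are Lipschitz and agree outside $E$. By pathwise uniqueness \cite{Tanaka}, solutions with the same $X_0$ and $B$ coincide up to time $\tau$. The two laws of $X^N$ are therefore within total variation distance $1/2$. Assouad's lemma \cite[Section 2.7]{Tsybakov} and \eqref{eq:sep} bound the minimax risk below by a multiple of $\#I\cdot\gamma\,2^{-l(s+d)}\simeq\rho^s$.\qed

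\subsection{Proof of Lemma \ref{lem:occ}}

Let $m=\lceil1/D\rceil$, so that $1\le mD\le2$. Let $K=\lfloor(N-2)/(2m)\rfloor$, so that $Km\simeq N$ for large $N$. Then $\nu(E)\ge\sum_{k=0}^{K-1}Y_k$, where
$$Y_k=\sum_{i=m+1}^{2m}\mathbf 1_E\big(X_{(2km+i)D}\big).$$
Let $\E_k$ denote expectation given the path up to time $2kmD$. By \eqref{eq:gauss}, each observation entering $Y_k$ has conditional density between two positive constants. The Markov property and \eqref{eq:gauss} then give
$$\E_kY_k\ge c_2mr^d,\qquad\E_kY_k^2\le C_3mr^dg,\qquad g=1+\sum_{j=1}^m\min\big(1,r^d(jD)^{-d/2}\big).$$
Since $c_1\sqrt D\le r\le1$,
$$g\le1+\frac1D\int_0^2\min(1,r^dt^{-d/2})\,dt\lesssim\frac{r^d}{D\,\mathfrak c(r)} .$$
Take $\lambda=c_2/(C_3g)$. From $e^{-u}\le1-u+u^2/2$ for $u\ge0$, we get $\E_ke^{-\lambda Y_k}\le\exp(-\lambda c_2mr^d/2)$. Iterating and applying Markov's inequality,
$$\PP\Big(\sum_kY_k\le c_2Kmr^d/4\Big)\le\exp\big(-\lambda c_2Kmr^d/4\big)\le e^{-cT\mathfrak c(r)}.$$
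This proves the lemma.\qed

\subsection{Proof of Lemma \ref{lem:entropy}}

In the coordinates $u_{lk}=2^{ld/2}v_{lk}/(\delta^s\beta_l)$, the box $\UU$ is $\{\sup|u_{lk}|\le1\}$. For part (a), round every coordinate towards zero. It suffices to count the resulting integer vectors.

On $\BB_\infty$ we have $|u_{lk}|<1$ if $2^l\delta>1$, and $|u_{lk}|\le(2^l\delta)^{-s-2}$ otherwise. The logarithm of the count is therefore $\lesssim n$, by the sum in \eqref{eq:mass}.

Now let $s>1+\alpha+d/2$ and put $\theta_l=\beta_l^2(2^l\delta)^{2s-d}$. On each side of $2^l\delta=1$, this is a positive power of $2^l\delta$. Since $\#I_l\lesssim n(2^l\delta)^d$, it follows that
\begin{equation}\label{eq:sum}
\sum_l\#I_l\;\varphi(\theta_l)\lesssim n
\end{equation}
for every $\varphi\ge0$ with $\varphi(\theta)\lesssim1+\log(1/\theta)$ for $\theta\le1$ and $\varphi(\theta)\lesssim e^{-c\theta}$ for $\theta>1$.

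The ball $\BB_2$ is $\{\sum\theta_lu_{lk}^2\le n\}$. The number of integer vectors in it is at most $e^n\prod_{l,k}\sum_{j\in\mathbb Z}e^{-\theta_lj^2}$. Part (a) follows from \eqref{eq:sum} with $\varphi(\theta)=\log\sum_je^{-\theta j^2}$.

In part (b), the coordinate $u_{lk}$ of $W$ has variance at most $C/\theta_l$. \v Sid\'ak's inequality \cite{Sidak} gives $\PP(W\in\UU)\ge\prod_{l,k}\PP(|u_{lk}|\le1)$. The claim follows from \eqref{eq:sum} with $\varphi(\theta)=-\log\PP(|\mathcal N(0,C/\theta)|\le1)$.\qed

\end{document}
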